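\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\lab}{\lambda_{a,b}}
\newcommand{\Sha}{\mathrm{III}}
\newcommand{\RRe}{\operatorname{Re}}
\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title[Mean central values of elliptic curves]{Mean central values for almost all twists of the family of all elliptic curves}
\author{Claude}
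\date{Autonomous unpublished manuscript}

\begin{abstract}
Young conjectured an asymptotic formula for the mean of the central values $L(1/2,E)$ over elliptic curves over $\QQ$ of height at most $X$. The same prediction can be made after twisting every curve by a fixed integer $d$. We prove it unconditionally, to any prescribed accuracy, for all but $O(\log X)$ of the square-free $d\equiv1 \pmod{24}$ up to a small power of $X$. In particular, we evaluate the first moment over all curves of height at most $X$ and any set of such twists whose size grows faster than $\log X$. Earlier unconditional results need a number of twists which is a power of the conductor. We also obtain the mean order of the Tate--Shafarevich group, weighted by Tamagawa numbers, in the same families. No hypothesis on zeroes or on root numbers is used. The method does not identify the exceptional twists, and the case $d=1$ remains open.
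\end{abstract}

\maketitle

\section{Introduction}

The conjectures of Keating and Snaith \cite{KS}, refined by Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS}, predict the moments of the central values in a family of L-functions. For elliptic curves these predictions have arithmetic content, as the Birch and Swinnerton-Dyer formula turns them into statements about Tate--Shafarevich groups. The first moment over the quadratic twists of one curve was obtained by Bump, Friedberg and Hoffstein \cite{BFH}, Murty and Murty \cite{MM} and Iwaniec \cite{Iw}. Much less is known when the $j$-invariant varies.

Our subject is the family of all elliptic curves. Each elliptic curve over $\QQ$ has a unique equation
$$E_{a,b}:y^2=x^3+ax+b,\qquad \Delta=4a^3+27b^2\neq0,$$
where $(a,b)\in\ZZ^2$ is \emph{reduced}, that is, no prime satisfies both $p^4\mid a$ and $p^6\mid b$. Its height is $\max(4|a|^3,27b^2)$. Let $\D$ be the set of positive square-free integers $d\equiv 1\pmod{24}$, and write $E^{(d)}$ for the quadratic twist of $E$ by $d$. For $d\in\D$, put
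$$\F_d(X)=\bigl\{E_{a,b}^{(d)} : E_{a,b}\text{ has height at most }X,\ (\Delta,d)=1\bigr\}.$$
Then $\F_1(X)$ is the set of all curves of height at most $X$. In general $\F_d(X)$ is the set of all curves of height at most $d^6X$ with Kodaira type $\mathrm{I}_0^*$ at each prime dividing $d$. We normalise $L(s,E)$ to have centre $1/2$, and define
$$M(\F_d;X)=\frac1{|\F_d(X)|}\sum_{E\in\F_d(X)}L(\tfrac12,E).$$
Young \cite{Y3} worked out the moment conjectures for elliptic curves ordered by height. For the first moment, the prediction is
\begin{equation}\label{prediction}
M(\F_d;X)\sim\A(d),
\end{equation}
where $\A(d)$ is the product of the averages of the local factors.

Two difficulties stand in the way of \eqref{prediction}. The first is that the family is thin: it has about $X^{5/6}$ members, of conductor about $X$. The second is the root number, which multiplies the dual sum of the approximate functional equation. It is essentially the M\"obius function of $\Delta$ times a Jacobi symbol (see \cite{He}), and it is not known to have mean zero. In his work on non-vanishing \cite{Y2}, Young made the dual sum short and the principal sum long. He treated the principal sum under the Generalized Riemann Hypothesis, and the dual sum under a hypothesis on the distribution of the root numbers. Without hypotheses, one can instead average over $d$ for each curve separately. This requires $d$ to run up to a power of the conductor; see for instance Hoffstein and Kontorovich \cite{HK}.

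We show that very little averaging over $d$ is needed. For a smoothed version $M(\F_d;W,X)$ of the mean, and an absolute constant $\delta>0$, Theorem \ref{main} gives
\begin{equation}\label{intro}
\sum_{d\in\D,\ d\le X^\delta}\bigl|M(\F_d;W,X)-\A(d)\bigr|^2\ll\log X .
\end{equation}
The sum has about $X^\delta$ terms, and $\A(d)$ is bounded away from zero. Hence \eqref{prediction} holds to any given accuracy with $O(\log X)$ exceptions, and it holds on average over $d\le D$ as soon as $D/\log X\to\infty$ and $D\le X^\delta$ (Corollary \ref{sharp}). To our knowledge, this is the first unconditional asymptotic formula for a moment of central values of elliptic curves over $\QQ$ in which each curve has fewer twists than any power of its conductor. Corollary \ref{sha} gives the consequence for Tate--Shafarevich groups. We stress that \eqref{prediction} is not proved here for any one specified value of $d$, and so Young's conjecture itself is left open.

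The results are stated in Section \ref{family}. In Section \ref{long} we average the Dirichlet coefficients $\lambda_E(n)$ over the family for $n$ slightly beyond $X^{2/3}$. The evaluation of the complete sums and the use of reciprocity there are due to Young \cite{Y1}, and the idea of replacing the Riemann Hypothesis by the large sieve is due to Baier and Zhao \cite{BZ}; those papers deal with prime $n$. Passing the exponent $2/3$ leaves a dual sum of length at most $X^{1/3}$, whose square can be averaged as well. In Section \ref{sums} we use this to show that the dual sums for different $d$ are almost orthogonal as functions of the curve. The root number of $E_{a,b}$ is a single bounded function, so it can correlate with only a few of them. Twisting, by $-1$, was used to control root numbers in this family by Bhargava and Shankar \cite{BS}. Section \ref{exceptional} comments on the exceptional set.

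\section{The family of all elliptic curves and its twists}\label{family}

For any $(a,b)\in\ZZ^2$ and any prime $p\ge5$, let
$$\lab(p)=-\frac1{\sqrt p}\sum_{x\bmod p}\leg{x^3+ax+b}{p},$$
and let $\psi_{a,b}(p)$ be $1$ if $p\nmid\Delta$ and $0$ otherwise. We define $\lab(n)$ by
$$\sum_{n\ge1}\frac{\lab(n)}{n^s}=\prod_{p\ge5}\Bigl(1-\frac{\lab(p)}{p^s}+\frac{\psi_{a,b}(p)}{p^{2s}}\Bigr)^{-1}.$$
Then $\lab(n)=0$ unless $(n,6)=1$, we have $|\lab(n)|\le\tau(n)$, and $\lab(p^j)$ depends only on $(a,b)$ modulo $p$. Suppose that $\Delta\ne0$. The factor at $p\geq 5$ is $1$ if $p^4\mid a$ and $p^6\mid b$, and otherwise it is the local factor $L_p(s,E_{a,b})$.

We write $\av{F}$ for the mean of a periodic function $F$ on $\ZZ^2$, and we omit the subscripts $a,b$ inside such means. We put $e(x)=e^{2\pi ix}$ and $\theta(d)=\varphi(d)/d$. For $d\in\D$, we put $\chi_d(n)=(\frac nd)$, and note that $\chi_d(-1)=\chi_d(2)=\chi_d(3)=1$. In exponents, $\varepsilon$ is an arbitrarily small positive number which may change from line to line.

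\begin{lemma}\label{local}
Let $p\ge5$.
\begin{enumerate}
\item[(i)] We have $\av{(\frac\Delta p)}=0$, and $\av{\lambda(p^j)}=\av{(\frac\Delta p)\lambda(p^j)}=0$ for odd $j$.
\item[(ii)] We have $\av{\lambda(p)^2}=\av{\psi(p)}=1-1/p$, and so $\av{\lambda(p^2)}=0$.
\item[(iii)] If $p\nmid a$, the means of $\lab(p)^2$ and of $\psi_{a,b}(p)$ over $b$ modulo $p$ are $1+O(1/p)$.
\item[(iv)] We have $\av{(\frac\Delta p)\lambda(p^2)}\ll1/p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sum of $(\frac\Delta p)$ over $b$ is $-(\frac{27}p)$ if $p\nmid a$, and $(p-1)(\frac{27}p)$ if $p\mid a$. For a non-residue $u$, the substitution $(a,b)\mapsto(u^2a,u^3b)$ fixes $(\frac\Delta p)$ and multiplies $\lab(p^j)$ by $(-1)^j$. This gives (i).

Let $F(x)=x^3+ax+b$, so that $\lab(p)^2=p^{-1}\sum_{x,y}(\frac{F(x)F(y)}p)$. For $x\ne y$, the pair $(F(x),F(y))$ runs over $\FF_p^2$ as $(a,b)$ does. Only $x=y$ then contributes to $\av{\lambda(p)^2}$, which equals $1-1/p$. Exactly $p$ pairs have $\Delta\equiv0$, and $\lambda(p^2)=\lambda(p)^2-\psi(p)$. This gives (ii).

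The sum of $(\frac{F(x)F(y)}p)$ over $b$ is $p-1$ if $(x-y)(x^2+xy+y^2+a)\equiv0$, and $-1$ otherwise. For $p\nmid a$ this congruence has $2p+O(1)$ solutions. Also, $\Delta\equiv0$ for at most two values of $b$. This gives (iii).

For (iv), translation in $x$ allows us to average over all monic cubics $F$. The inseparable ones contribute $O(1/p)$ to each mean below. If $F$ is separable with $r$ roots in $\FF_p$, the quadratic character of its discriminant $-\Delta$ is $1-2r+r(r-1)$. Put $\sigma(x,y)=\sum_z(\frac{(x-z)(y-z)}p)$, which is $p-1$ for $x=y$ and $-1$ otherwise. Writing $F$ as a product of a linear factor and a monic quadratic $F_2$, or of three linear factors, we find
\begin{align*}
\av{r\lambda(p)^2}&=\frac1{p^4}\sum_{x,y}\sigma(x,y)\sum_{F_2}\leg{F_2(x)F_2(y)}p=1+O(1/p),\\
\av{r(r-1)\lambda(p)^2}&=\frac1{p^4}\sum_{x,y}\sigma(x,y)^3+O(1/p)=1+O(1/p).
\end{align*}
Together with (ii), this gives $\av{(\frac\Delta p)\lambda(p)^2}\ll1/p$. Finally, $\av{(\frac\Delta p)\psi(p)}=0$ by (i).
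\end{proof}

For $\Delta\neq0$, let $\Phi_0(a,b)=L_2(\frac12,E_{a,b})L_3(\frac12,E_{a,b})$ if $(a,b)$ is reduced at $2$ and $3$, and let $\Phi_0(a,b)=0$ otherwise.

\begin{lemma}\label{twothree}
The function $\Phi_0$ depends only on $(a,b)$ modulo $6^7$.
\end{lemma}

\begin{proof}
Let $p\in\{2,3\}$, and let $(a,b)$ be reduced at $p$. A minimal model at $p$ is reached by a substitution $x=u^2x'+r$, $y=u^3y'+u^2sx'+t$, with $r,s,t\in\ZZ_p$ and $u$ a power of $p$. Since $c_4=-48a$ and $c_6=-864b$, we have $u\in\{1,p\}$. For $u=p$, each new coefficient is an integer polynomial in $a,b,r,s,t$ divided by $p^j$, with $j\le6$. Whether such a substitution gives an integral equation, and the reduction of that equation, therefore depend only on $(a,b)$ modulo $p^7$.
\end{proof}

We extend $\Phi_0$ to $\ZZ^2$ by periodicity. Let $\A_p$ be the mean of $L_p(\frac12,E_{a,b})$ over the reduced pairs in $\ZZ_p^2$, which have measure $1-p^{-10}$. Then
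\begin{equation}\label{Ap}
\av{\Phi_0}=\prod_{p\le3}(1-p^{-10})\A_p,\qquad (1-p^{-10})\A_p=G_p-p^{-10}\quad(p\ge5),
\end{equation}
where $G_p=\sum_{j\ge0}\av{\lambda(p^j)}p^{-j/2}$. Lemma \ref{local} shows that $G_p=1+O(p^{-2})$. An expression for $G_p$ in terms of traces of Hecke operators follows from \cite[Proposition 4.2]{Y3}. We set
$$\A(d)=\prod_{p\nmid d}\A_p,$$
so that $\A(d)\asymp1$. For $d=1$, the following is the first moment case of the conjecture of \cite{Y3}, except that Young imposes congruence conditions at $2$ and $3$.

\begin{conjecture}\label{conj}
For each $d\in\D$, we have $M(\F_d;X)\to\A(d)$ as $X\to\infty$.
\end{conjecture}

Fix a non-negative, non-zero function $W\in C_c^\infty(\RR^2)$. Implied constants may depend on $W$. We put $W_X(a,b)=W(aX^{-1/3},bX^{-1/2})$ and
$$M(\F_d;W,X)=\frac{\sum L(\frac12,E_{a,b}^{(d)})W_X(a,b)}{\sum W_X(a,b)},$$
where both sums are over the reduced pairs with $\Delta\ne0$ and $(\Delta,d)=1$. We fix the constants
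$$\delta=10^{-6},\qquad\eta=10^{-4},$$
which we have not tried to optimise.

\begin{theorem}\label{main}
For all large $X$,
$$\sum_{d\in\D,\ d\le X^\delta}\bigl|M(\F_d;W,X)-\A(d)\bigr|^2\ll\log X.$$
\end{theorem}

\begin{corollary}\label{sharp}
For each $\varepsilon>0$, we have $|M(\F_d;X)-\A(d)|\le\varepsilon$ for all but $O_\varepsilon(\log X)$ of the $d\in\D$ with $d\le X^\delta$. If $\mathcal S=\mathcal S(X)$ is any set of such $d$ with $|\mathcal S|/\log X\to\infty$, then
$$\frac1{|\mathcal S|}\sum_{d\in\mathcal S}|M(\F_d;X)-\A(d)|\longrightarrow0.$$
\end{corollary}

Let $S(E)=|\Sha(E)|\prod_pc_p(E)/|E(\QQ)_{\rm tors}|^2$ if $L(\frac12,E)\ne0$, and $S(E)=0$ otherwise. Here $c_p(E)$ is the Tamagawa number. The preprint \cite{OAI} proves the full Birch and Swinnerton-Dyer formula for every elliptic curve over $\QQ$ whose $q^\infty$-Selmer group has corank at most one for some prime $q$. By the theorem of Kolyvagin \cite{Ko}, this covers every curve with $L(\frac12,E)\ne0$. We use \cite{OAI} only for the next corollary.

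\begin{corollary}\label{sha}
There is an absolute constant $C_0>0$ such that, for each $\varepsilon>0$ and all but $O_\varepsilon(\log X)$ of the $d\in\D$ with $d\le X^\delta$,
$$\Bigl|\frac{(d^6X)^{-1/12}}{|\F_d(X)|}\sum_{E\in\F_d(X)}S(E)-C_0\A(d)\Bigr|\le\varepsilon.$$
\end{corollary}

The power $1/12$ of the height is the one used to calibrate the model for ranks in \cite{PPVW}. These three results are proved at the end of Section \ref{sums}.

\section{Long averages of the Dirichlet coefficients}\label{long}

In this section $Y$ is large, $A=Y^{1/3}$ and $B=Y^{1/2}$. For a function $F$ on $(\ZZ/c\ZZ)^2$, let $\widehat F(h,k)$ be the mean of $F(a,b)e((ah+bk)/c)$. Poisson summation reads
\begin{equation}\label{poisson}
\sum_{a,b\in\ZZ}F(a,b)W_Y(a,b)=Y^{5/6}\sum_{h,k\in\ZZ}\widehat F(h,k)\,\widehat W\Bigl(\frac{hA}c,\frac{kB}c\Bigr).
\end{equation}
We abbreviate $\widehat W(0,0)$ to $\widehat W(0)$.

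\begin{theorem}\label{level}
Let $q\le Y^{\eta/4}$, and let $\Phi$ be a function on $(\ZZ/q\ZZ)^2$ with $|\Phi|\le1$. Put
\begin{multline*}
R(n_1,n_2)=Y^{-5/6}\sum_{a,b\in\ZZ}\Phi(a,b)\lab(n_1)\lab(n_2)W_Y(a,b)\\
-\widehat W(0)\av{\Phi\lambda(n_1)\lambda(n_2)}.
\end{multline*}
Then
$$\sum_{n_1n_2\le Y^{2/3+\eta}}\frac{|R(n_1,n_2)|}{\sqrt{n_1n_2}}\ll Y^{-\eta}.$$
\end{theorem}

The proof needs two lemmas. Fix integers $u,v,j$ and a positive integer $Q$ divisible by $12$. For $k\ne0$ and $n\geq1$ with $(n,Qk)=1$, let
$$C_k(n)=\leg kn e\Bigl(\frac{\bar nvk}Q\Bigr)\sum_{h\bmod Qk^2}e\Bigl(\frac{\bar n(h^3+uk^2h)+jh}{Qk^2}\Bigr),$$
where $\bar n$ is the inverse of $n$ modulo $Qk^2$. Let $C_k(n)=0$ if $(n,Qk)>1$. This function of $n$ has period $Qk^2$. We write $k\sim\kappa$ for $\kappa\le|k|<2\kappa$.

\begin{lemma}\label{complete}
Let $\kappa,N\ge1$ and $|z_k|\le1$. Uniformly in $u,v,j$ and $n$,
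\begin{equation}\label{Ctrivial}
\sum_{k\sim\kappa}|C_k(n)|\ll(Q\kappa)^\varepsilon Q^{2/3}\kappa^2,
\end{equation}
and
\begin{equation}\label{Csieve}
\sum_{N\le n<2N}\Bigl|\sum_{k\sim\kappa}z_kC_k(n)\Bigr|\ll(Q\kappa)^\varepsilon NQ^{2/3}\kappa^{2-1/12}\Bigl(1+\frac{Q\kappa^4}N\Bigr)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $|k|=k'k^*$, where $k'$ is the product of the primes $p\nmid Q$ with $p\,\|\,k$. Then $k^*$ is a square-full number times a divisor of $Q$. The sum over $h$ factors into sums modulo $p^2$, for $p\mid k'$, and one sum modulo $Q(k^*)^2$. In each of them the phase is a cubic polynomial with invertible leading coefficient. A sum modulo $p^2$ is at most $2p$ in absolute value, because the derivative has at most two roots modulo $p$. To the last sum we apply Hua's bound \cite[Theorem 7.1]{Va}: a complete cubic sum modulo $c$, whose non-constant coefficients have no common factor with $c$, is $O(c^{2/3+\varepsilon})$. Hence
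\begin{equation}\label{Cbound}
C_k(n)\ll(Q|k|)^\varepsilon Q^{2/3}|k|(k^*)^{1/3}.
\end{equation}
The sum of $t^{-2/3}$ over square-full $t$ converges, so $\sum_{k\sim\kappa}(k^*)^{1/3}\ll Q^\varepsilon\kappa$. This proves \eqref{Ctrivial}.

We claim that $C_{k_1}(n)\overline{C_{k_2}(n)}$ has mean zero in $n$ unless $k_1'\mid k_2$. Suppose that $p\mid k_1'$ and $p\nmid k_2$, and fix $h$ in the sum defining $C_{k_1}$. By quadratic reciprocity and the Chinese remainder theorem, the corresponding term is a function of period prime to $p$ multiplied by
$$\leg npe\Bigl(\frac{\gamma h^3\bar n}{p^2}\Bigr),$$
for some $\gamma$ prime to $p$. The sum of this over the units $n$ modulo $p^2$ is zero if $p\nmid h$, since the additive character has conductor $p^2$. It is also zero if $p\mid h$, since the additive character is then trivial. This proves the claim.

For each $k_2\sim\kappa$, there are $O((Q\kappa)^\varepsilon\kappa^{1/2})$ values $k_1\sim\kappa$ with $k_1'\mid k_2$. We use \eqref{Cbound}, with $k_1^*\le2\kappa$, and find that the mean square of $\sum_kz_kC_k(n)$ over a period is
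$$\ll(Q\kappa)^\varepsilon Q^{4/3}\kappa^2\cdot\kappa^{1/2}\kappa^{1/3}\sum_{k_2\sim\kappa}(k_2^*)^{1/3}\ll(Q\kappa)^\varepsilon Q^{4/3}\kappa^{23/6}.$$
Now write $\sum_kz_kC_k(n)=\sum_\alpha c_\alpha e(\alpha n)$, where $\alpha$ runs over the distinct elements of $\QQ/\ZZ$ with denominator dividing some $Qk^2$. The mean square is $\sum|c_\alpha|^2$, and the $\alpha$ are spaced at least $(16Q\kappa^4)^{-1}$ apart. The dual form of the large sieve \cite[Theorem 7.7]{IK} gives
$$\sum_{N\le n<2N}\Bigl|\sum_\alpha c_\alpha e(\alpha n)\Bigr|^2\ll(N+Q\kappa^4)\sum_\alpha|c_\alpha|^2,$$
and \eqref{Csieve} follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{squarefree}
Let $12\mid Q$, and let $\Psi$ be a function on $(\ZZ/Q\ZZ)^2$ with $|\Psi|\le1$. Suppose that $N\ge2$, $1\le\Omega\le Y$ and $Q^2N\le\Omega Y^{2/3}$. Then
$$\sum_{\substack{N\le n<2N\\(n,Q)=1}}\frac{\mu^2(n)}{\sqrt n}\Bigl|Y^{-5/6}\sum_{a,b\in\ZZ}\Psi(a,b)\lab(n)W_Y(a,b)\Bigr|\ll\Omega^5Y^{-1/700}.$$
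\end{lemma}

\begin{proof}
For square-free $n$ prime to $6$, we have
$$\lab(n)=\frac{\mu(n)}{\sqrt n}\sum_{x\bmod n}\leg{x^3+ax+b}n.$$
In its Fourier coefficient at $(h,k)$, the sum over $b$ is a Gauss sum, and the sum over $a$ forces $h\equiv kx\pmod n$. As in \cite{Y1}, this coefficient is therefore
$$\frac{\epsilon_n}n\leg kne\Bigl(-\frac{h^3\bar k^2}n\Bigr),$$
where $|\epsilon_n|=1$ and $\epsilon_n$ depends only on $n$. It vanishes for $k=0$, since $n>1$.

We apply \eqref{poisson} with $c=Qn$. By the Chinese remainder theorem, the Fourier coefficient of $\Psi\lambda(n)$ at $(h,k)$ is
$$\widehat\Psi(\bar nh,\bar nk)\,\frac{\epsilon_n}n\leg{Qk}ne\Bigl(-\frac{h^3\overline{Qk^2}}n\Bigr).$$
The first factor is the mean of $\Psi(u,v)e(\bar n(uh+vk)/Q)$ over $(u,v)$ modulo $Q$. It suffices to bound the contribution of one pair $(u,v)$ uniformly. In the last factor we use the reciprocity formula
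$$-\frac{\overline{Qk^2}}n\equiv\frac{\bar n}{Qk^2}-\frac1{Qk^2n}\pmod1,$$
and we then apply Poisson summation to $h$ modulo $Qk^2$. The quantity to be bounded becomes
\begin{equation}\label{afterpoisson}
N^{-3/2}\sum_{N\le n<2N}\Bigl|\sum_{k\ne0}\sum_{j\in\ZZ}\frac{C_k(n)I_k(n)}{Qk^2}\Bigr|,
\end{equation}
where both $C_k$ and
$$I_k(y)=\int_\RR\widehat W\Bigl(\frac{xA}{Qy},\frac{kB}{Qy}\Bigr)e\Bigl(-\frac{x^3}{Qk^2y}-\frac{jx}{Qk^2}\Bigr)dx$$
depend on $j$.

Put $H=QN/A$ and $K=QN/B$. Since $A^3=B^2$, we have $H^3=QK^2N$ and $QK^2/H=Q^2N/A^2\le\Omega$. The decay of $\widehat W$ allows us to assume that $|k|\le KY^\varepsilon$. After the substitution $x=Hz$, the cubic part of the phase is $-(K^2/k^2)(N/y)z^3$. Repeated integration by parts then gives, for $N\le y\le2N$ and $j\neq0$,
$$I_k(y)\ll_iH\Bigl(\frac{Q(k^2+K^2)}{H|j|}\Bigr)^i\qquad(i\ge0).$$
So we may also assume that $|j|\le\Omega Y^{3\varepsilon}$. Both truncations cost $O(Y^{-1})$.

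Fix $j$ and a dyadic range $k\sim\kappa$, with $1\le\kappa\le KY^\varepsilon$. Let $\Sigma$ be the corresponding part of \eqref{afterpoisson}, and put
$$\rho=\kappa^4/N,\qquad J=1+K^2/\kappa^2.$$
The third derivative test gives $I_k(y)\ll(Q\kappa^2N)^{1/3}$. With \eqref{Ctrivial}, this yields
\begin{equation}\label{first}
\Sigma\ll Y^\varepsilon N^{-1/2}(Q\kappa^2)^{-1}(Q\kappa^2N)^{1/3}Q^{2/3}\kappa^2=Y^\varepsilon\rho^{1/6}.
\end{equation}
Differentiating under the integral gives $NI_k'(y)\ll HJ\ll(Q\kappa^2N)^{1/3}J^{4/3}$. We write $I_k(n)=I_k(N)+\int_N^nI_k'(y)\,dy$, take absolute values inside the integral, extend it to $[N,2N]$, and apply \eqref{Csieve} for each $y$. This yields
\begin{equation}\label{second}
\Sigma\ll Y^\varepsilon\rho^{1/6}J^{4/3}(1+Q\rho)^{1/2}\kappa^{-1/12}.
\end{equation}

From $Q^2N\le\Omega Y^{2/3}$ and $1\le\kappa\le KY^\varepsilon$, we obtain
$$Q\rho\ll Y^\varepsilon\frac{Q^5N^3}{Y^2}\le Y^\varepsilon\Omega^3,\qquad
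\frac{K^2}{\kappa^2}=\frac{Q^2N^{3/2}}{Y\rho^{1/2}}\le\frac{\Omega^{3/2}}{\rho^{1/2}},\qquad
N\ge\frac{Y^{1/3-\varepsilon}}\Omega.$$
Hence $J\ll Y^\varepsilon\Omega^{3/2}\rho^{-1/2}$. As $\kappa=(\rho N)^{1/4}$, the bound \eqref{second} gives
$$\Sigma\ll\Omega^4\rho^{-25/48}Y^{-1/144+\varepsilon}.$$
We use this if $\rho\ge Y^{-1/100}$, and \eqref{first} otherwise. In both cases $\Sigma\ll\Omega^4Y^{-1/600+\varepsilon}$. Summing over $j$ and $\kappa$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{level}]
We may assume that $(n_1n_2,6)=1$. Let $n$ be the product of the primes $p\nmid q$ with $p\,\|\,n_1n_2$, and put $t_i=n_i/(n_i,n)$ and $t=t_1t_2$. Then
$$\Phi\lambda(n_1)\lambda(n_2)=\Psi\lambda(n),\qquad\Psi=\Phi\lambda(t_1)\lambda(t_2)\ll Y^\varepsilon.$$
The function $\Psi$ has period
$$Q=12q\prod_{p\mid t,\ p\nmid q}p\le12q\sqrt t,$$
and $(n,Q)=1$. Each pair $(n,t)$ comes from $O(Y^\varepsilon)$ pairs $(n_1,n_2)$. Since $t$ is a square-full number times a divisor of $q$, we have $\sum_tt^{-1/2}\ll Y^\varepsilon$.

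For $n>1$, we have $\av{\Psi\lambda(n)}=0$. We fix $t_1,t_2$ and apply Lemma \ref{squarefree} to the dyadic ranges with $N\le Y^{2/3+\eta}/t$, taking $\Omega=144Y^{3\eta/2}$. The total contribution is $O(Y^{15\eta/2-1/700+\varepsilon})=O(Y^{-\eta})$.

For $n=1$, we apply \eqref{poisson} with $c=Q$. The term $h=k=0$ is the main term. The terms with $k\ne0$ are negligible, since $Q\le Y^{2/5}$. Let $w$ be the product of the primes $p\nmid q$ with $p^2\,\|\,t$. At such a prime the factor of $\Psi$ is $\lambda(p)^2$ or $\lambda(p^2)$. By Lemma \ref{local}(iii), its Fourier coefficient at $(h,0)$ is $O(1/p)$ when $p\nmid h$. Thus $\widehat\Psi(h,0)\ll Y^\varepsilon|h|/w$ for $h\ne0$. Also $Q\le12qw(t/w^2)^{1/3}=12q(wt)^{1/3}$. Therefore
$$R(t_1,t_2)\ll\frac{Y^\varepsilon}w\Bigl(\frac QA\Bigr)^2+Y^{-1}\ll q^2t^{2/3}Y^{-2/3+\varepsilon}\ll Y^{-1/5},$$
which is enough.
\end{proof}

\section{The principal sum and the dual sum}\label{sums}

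We first work with pairs $(a,b)$ which need not be reduced at the primes $p\ge5$. Let $Y$ be large and $D=Y^{2\delta}$. Let $\B$ be the set of integer pairs in a box $|a|\ll Y^{1/3}$, $|b|\ll Y^{1/2}$ which contains the support of $W_Y$. For $\Delta\ne0$, $\ell\ge1$ and $d\in\D$ with $(d,\ell\Delta)=1$, put
$$\LL_{a,b}(s;d,\ell)=\sum_{(n,\ell)=1}\frac{\lab(n)\chi_d(n)}{n^s}.$$
Write $E=E_{a,b}$, and let $f$ be the product of the primes $p\ge5$ with $p^4\mid a$ and $p^6\mid b$. Then
\begin{equation}\label{imprimitive}
\LL_{a,b}(s;d,\ell)=P(s)L(s,E^{(d)}),\qquad P(s)=\prod_{p\mid6\ell f}L_p(s,E^{(d)})^{-1},
\end{equation}
so $\LL_{a,b}$ is entire by modularity \cite{BCDT}. We will evaluate
$$T(Y;d,\ell)=Y^{-5/6}\sum_{\substack{\Delta\ne0\\(\Delta,d)=1}}\Phi_0(a,b)\,\LL_{a,b}(\tfrac12;d,\ell)\,W_Y(a,b).$$
Until the proof of Theorem \ref{main}, we assume that $\ell\le D$, and $d$ runs over the elements of $\D$ with $d\le D$ and $(d,\ell)=1$.

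Fix a smooth function $g\ge0$ of integral $1$, supported in $[\frac23+\frac\eta2,\frac23+\eta]$. We define
$$G(s)=\int g(t)Y^{ts}\,dt,\qquad V(n)=\frac1{2\pi i}\int_{(1)}\frac{G(s)}{n^s}\frac{ds}s=\int_{Y^t>n}g(t)\,dt.$$
Then $0\le V\le1$, with $V(n)=1$ for $n\le Y^{2/3}$ and $V(n)=0$ for $n\ge Y^{2/3+\eta}$. Let $\sigma_0=1/\log Y$. On the line $\RRe s=\sigma_0$, integration by parts gives $G(-s)\ll(1+|s|\log Y)^{-3}$, and so
\begin{equation}\label{Gint}
\int_{(\sigma_0)}(1+|s|)\,|G(-s)|\,\frac{|ds|}{|s|}\ll1.
\end{equation}
We also put
$$Z_{a,b}(s;d)=\sum_{\substack{n\le Y^{1/3}\\(n,\ell)=1}}\frac{\lab(n)\chi_d(n)}{n^{1/2+s}},$$
and for $\Delta\neq0$ we let $m(a,b)$ be the largest integer whose square divides $\Delta$.

\begin{lemma}\label{afe}
Let $(a,b)\in\B$, with $\Delta\ne0$ and $(\Delta,d)=1$, and let $m=m(a,b)$. Then
\begin{multline*}
\LL_{a,b}(\tfrac12;d,\ell)=\sum_{(n,\ell)=1}\frac{\lab(n)\chi_d(n)}{\sqrt n}V(n)\\
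+\frac{\chi_d(\Delta)}{2\pi i}\int_{(\sigma_0)}\xi_{a,b}(s)\,d^{2s}Z_{a,b}(s;d)\,G(-s)\frac{ds}s+O(Y^{-1}).
\end{multline*}
Here $\xi_{a,b}(s)\ll(\ell m)^\varepsilon(1+|s|)$, and $\xi_{a,b}$ depends on $d$ only through the signs $\chi_d(p)$ for $p\mid\ell m$.
\end{lemma}

\begin{proof}
The sum over $n$ equals $\frac1{2\pi i}\int_{(1)}\LL_{a,b}(\frac12+s;d,\ell)G(s)\frac{ds}s$. We move the contour to $\RRe s=-1$ and replace $s$ by $-s$. This shows that $\LL_{a,b}(\frac12;d,\ell)$ is the sum over $n$ plus
$$\frac1{2\pi i}\int_{(1)}\LL_{a,b}(\tfrac12-s;d,\ell)\,G(-s)\frac{ds}s.$$
Let $N_E$ and $\omega_E$ be the conductor and root number of $E$. As $(d,N_E)=1$, those of $E^{(d)}$ are $N_Ed^2$ and $\omega_E\chi_d(-N_E)$. A prime $p\ge5$ with $p\,\|\,\Delta$ divides $N_E$ exactly once. Hence all primes in $r=16|\Delta|/N_E$ divide $6m$, and $\chi_d(-N_E)=\chi_d(\Delta)\chi_d(r)$. The functional equation and \eqref{imprimitive} give
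$$\LL_{a,b}(\tfrac12-s;d,\ell)=\chi_d(\Delta)\,\xi_{a,b}(s)\,d^{2s}\LL_{a,b}(\tfrac12+s;d,\ell),$$
where
$$\xi_{a,b}(s)=\omega_E\,\chi_d(r)\Bigl(\frac{N_E}{4\pi^2}\Bigr)^s\frac{\Gamma(1+s)}{\Gamma(1-s)}\frac{P(\frac12-s)}{P(\frac12+s)}.$$
This function is holomorphic for $\RRe s\ge0$. Since $f\mid m$ and $\chi_d(2)=\chi_d(3)=1$, it depends on $d$ as stated. On $\RRe s=\sigma_0$, each prime contributes $O(1)$ to the quotient of the values of $P$, and the stated bound follows from Stirling's formula.

We expand $\LL_{a,b}(\frac12+s;d,\ell)$ as a Dirichlet series. For the terms $n\le Y^{1/3}$, we move the contour to $\RRe s=\sigma_0$. For the other terms, we move it to a large fixed abscissa $\sigma$. There $P(\frac12-s)\ll Y^\varepsilon(\ell f)^{2\sigma}$ and $G(-s)\ll Y^{-(2/3+\eta/2)\sigma}|s|^{-2\sigma-2}$. As $N_E\ll Yf^{-12}$, these terms contribute $O(Y^2(D^4Y^{-\eta/2})^\sigma)$. This is $O(Y^{-1})$ for large $\sigma$, because $8\delta<\eta/2$.
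\end{proof}

Accordingly, we write
$$T(Y;d,\ell)=T_1(d)+T_2(d)+O(Y^{-1}),$$
where $T_1(d)$ comes from the principal sum and $T_2(d)$ from the integral.

\begin{lemma}\label{principal}
We have $T_1(d)=\widehat W(0)\theta(d)\,t(d,\ell)+O(Y^{-\eta})$, where
$$t(d,\ell)=\av{\Phi_0}\prod_{p\nmid6d\ell}G_p.$$
\end{lemma}

\begin{proof}
There are $O(Y^{1/6})$ pairs in $\B$ with $\Delta=0$, and including them changes $T_1(d)$ by $O(Y^{-1/4})$. We apply Theorem \ref{level} with $n_2=1$ and $q=6^7d$, to the bounded function $\Phi_0\cdot1_{(\Delta,d)=1}$. By Lemma \ref{local}(ii), this gives
$$T_1(d)=\widehat W(0)\av{\Phi_0}\theta(d)\sum_{(n,6d\ell)=1}\frac{\av{\lambda(n)}\chi_d(n)}{\sqrt n}V(n)+O(Y^{-\eta}).$$
The function $\av{\lambda(n)}$ is multiplicative. It is supported on squares, so $\chi_d(n)$ can be dropped. It also vanishes at $p^2$, so $\sum_n|\av{\lambda(n)}|n^{-1/3}$ converges. Replacing $V(n)$ by $1$ therefore costs $O(Y^{-1/9})$.
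\end{proof}

For the dual sum we need to know that $m(a,b)$ is seldom large.

\begin{lemma}\label{squares}
The proportion $\nu(m)$ of pairs $(a,b)$ modulo $m^2$ with $m^2\mid\Delta$ is $O(m^{-5/3+\varepsilon})$. For $3\le M\le Y^{1/12}$, the number of $(a,b)\in\B$ with $\Delta\ne0$ and $m(a,b)>M$ is $O(Y^{5/6}M^{-1/2})$.
\end{lemma}

\begin{proof}
If $(a,p^k)=p^j$, there are $O(p^{\min(3j,k)/2})$ values of $b$ modulo $p^k$ with $p^k\mid\Delta$. Since $\min(3j,k)/2-j\le k/6$, the proportion of pairs with $p^k\mid\Delta$ is $O((k+1)p^{-5k/6})$. This gives the first claim.

If $m(a,b)>M$, then $m(a,b)$ has a divisor $m$ in $(M,M^2]$ or a prime factor $p>M$. In the first case $m^2\le Y^{1/3}$, so the number of pairs is
$$\ll Y^{5/6}\sum_{m>M}\nu(m)\ll Y^{5/6}M^{-1/2}.$$
In the second case, either $p$ divides both $a$ and $b$, or $b$ lies in one of two classes modulo $p^2$ determined by $a$. The primes $p\le Y^{2/5}$ thus give
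$$\ll\sum_{M<p\le Y^{2/5}}\Bigl(\frac{Y^{5/6}}{p^2}+\frac{Y^{1/2}}p+Y^{1/3}\Bigr)\ll\frac{Y^{5/6}}M+Y^{11/15}$$
pairs. If $p>Y^{2/5}$, then $cp^2-27b^2=4a^3$ for some $c$ with $0<|c|\ll Y^{1/5}$. For fixed $c$ and $a\ne0$, this equation has $O(Y^\varepsilon)$ solutions with $p,|b|\ll Y$, by the standard bound for representations by a binary quadratic form \cite{Es}. Together with the pairs having $a=0$, this gives $O(Y^{8/15+\varepsilon})$ pairs.
\end{proof}

The next lemma expresses the almost orthogonality of the dual sums.

\begin{lemma}\label{orthogonal}
Let $m\le D^3$ and $\RRe s=\sigma_0$. For any complex numbers $\beta_d$,
$$\sum_{\substack{(a,b)\in\B\\m^2\mid\Delta}}\Bigl|\sum_d\beta_d\,\chi_d(\Delta)Z_{a,b}(s;d)\Bigr|^2\ll\frac{Y^{5/6}\log Y}{m^{3/2}}\sum_d|\beta_d|^2\theta(d)^2.$$
\end{lemma}

\begin{proof}
Only the $d$ prime to $m$ contribute. We majorise the indicator function of $\B$ by a smooth weight, and expand the square. For each pair $d,d'$ we apply Theorem \ref{level} with
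$$\Phi=1_{m^2\mid\Delta}\,\chi_d(\Delta)\chi_{d'}(\Delta),\qquad q=m^2dd'\le D^8\le Y^{\eta/4}.$$
This is allowed because $n_1n_2\le Y^{2/3}$. Since $\sum_{d\le D}\theta(d)^{-2}\ll D$, the error terms contribute
$$\ll Y^{5/6-\eta}\Bigl(\sum_d|\beta_d|\Bigr)^2\ll DY^{5/6-\eta}\sum_d|\beta_d|^2\theta(d)^2,$$
and $DY^{-\eta}\le m^{-3/2}$.

The main term for the pair $d,d'$ is $\ll Y^{5/6}|\beta_d\beta_{d'}|\,U(d,d')$, where
$$U(d,d')=\sum_{\substack{n_1,n_2\le Y^{1/3}\\(n_1,d)=(n_2,d')=1}}\frac{|\av{\Phi\lambda(n_1)\lambda(n_2)}|}{\sqrt{n_1n_2}}.$$
By the Chinese remainder theorem, $U(d,d')$ is at most a product of local sums over the primes $p\le Y^{1/3}$. By Lemma \ref{local}, the local sum at $p$ is
$$\begin{cases}
1+1/p+O(p^{-3/2})&\text{if }p\nmid mdd',\\
1-1/p&\text{if $p$ divides both $d$ and $d'$},\\
O(p^{-2})&\text{if $p$ divides exactly one of $d$ and $d'$},\\
O(\nu(p^k))&\text{if }p^k\,\|\,m,\ k\ge1.
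\end{cases}$$
In the third case we have used parts (i) and (iv). With Lemma \ref{squares}, we obtain
$$U(d,d')\ll\frac{\log Y}{m^{3/2}}\,\theta(d)\theta(d')\prod_{p\mid dd'/(d,d')^2}\frac C{p^2}$$
for an absolute constant $C$. For fixed $d$, the sum of the last product over $d'$ is at most $\prod_p(1+Cp^{-2})$. The lemma now follows from the inequality $2xy\le x^2+y^2$.
\end{proof}

\begin{lemma}\label{dual}
We have $\displaystyle\sum_d|T_2(d)|^2\theta(d)^{-2}\ll\ell^\varepsilon\log Y$.
\end{lemma}

\begin{proof}
We first consider the pairs with $m(a,b)>D^3$, for a single $d$. We apply the Cauchy--Schwarz inequality, Lemma \ref{squares}, Lemma \ref{orthogonal} with $m=1$, and \eqref{Gint}. These pairs contribute $O(Y^\varepsilon D^{-3/4})$ to $T_2(d)$, and hence $O(1)$ to the sum in the lemma.

Now fix $m\le D^3$, and let $T_{2,m}(d)$ be the contribution of the pairs with $m(a,b)=m$. It vanishes unless $(d,m)=1$. Take any $\beta_d$ with $\sum_d|\beta_d|^2\theta(d)^2=1$. We divide the $d$ prime to $m$ into at most $\tau(\ell m)$ classes $\mathcal C$, according to the signs $\chi_d(p)$ for $p\mid\ell m$. Within a class, $\xi_{a,b}$ does not depend on $d$. The condition $(\Delta,d)=1$ is enforced by the factor $\chi_d(\Delta)$. So \eqref{Gint} gives
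\begin{multline*}
\sum_{d\in\mathcal C}\beta_dT_{2,m}(d)\\
\ll\frac{(\ell m)^\varepsilon}{Y^{5/6}}\sup_{\RRe s=\sigma_0}\sum_{\substack{(a,b)\in\B\\m^2\mid\Delta}}\Bigl|\sum_{d\in\mathcal C}\beta_dd^{2s}\chi_d(\Delta)Z_{a,b}(s;d)\Bigr|.
\end{multline*}
The root number $\omega_E$ no longer appears. The outer sum has $O(Y^{5/6}m^{-3/2})$ terms, and $|d^{2s}|\ll1$. By the Cauchy--Schwarz inequality and Lemma \ref{orthogonal}, the right side is $O((\ell m)^\varepsilon m^{-3/2}\sqrt{\log Y})$. Summing over the classes and taking the supremum over $\beta$, we get
$$\Bigl(\sum_d|T_{2,m}(d)|^2\theta(d)^{-2}\Bigr)^{1/2}\ll(\ell m)^\varepsilon m^{-3/2}\sqrt{\log Y}.$$
We conclude by summing over $m$ with the triangle inequality.
\end{proof}

Lemmas \ref{principal} and \ref{dual} together show that, for $\ell\le Y^{2\delta}$,
\begin{equation}\label{unsieved}
\sum_{\substack{d\in\D,\ d\le Y^{2\delta}\\(d,\ell)=1}}\Bigl|\frac{T(Y;d,\ell)}{\theta(d)}-\widehat W(0)\,t(d,\ell)\Bigr|^2\ll\ell^\varepsilon\log Y.
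\end{equation}
It remains to sieve for the reduced pairs.

\begin{proof}[Proof of Theorem \ref{main}]
Let $d\in\D$ with $d\le X^\delta$. Since $d$ is a square in $\QQ_2$ and $\QQ_3$, a reduced pair with $(\Delta,d)=1$ satisfies
$$L(\tfrac12,E_{a,b}^{(d)})=\Phi_0(a,b)\LL_{a,b}(\tfrac12;d,1).$$
We detect the pairs reduced at all $p\geq5$ by summing $\mu(\ell)$ over the $\ell$ prime to $6$ with $\ell^4\mid a$ and $\ell^6\mid b$. For such $\ell$, we have $\Phi_0(\ell^4a,\ell^6b)=\Phi_0(a,b)$ and $\lambda_{\ell^4a,\ell^6b}(n)=\lab(n)1_{(n,\ell)=1}$. The numerator of $M(\F_d;W,X)$ is therefore $X^{5/6}$ times
\begin{equation}\label{sieve}
\sum_{(\ell,6d)=1}\frac{\mu(\ell)}{\ell^{10}}\,T(X\ell^{-12};d,\ell).
\end{equation}
In the same way, counting lattice points shows that the denominator is
\begin{equation}\label{count}
X^{5/6}\,\widehat W(0)\theta(d)\prod_{p\nmid d}(1-p^{-10})+O(d^2X^{1/2}).
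\end{equation}

We split \eqref{sieve} into three ranges, and write $Y=X\ell^{-12}$.

For $\ell>X^{1/24}$ we use the convexity bound. The sum $T(Y;d,\ell)$ is empty unless $Y\gg1$, and it is $O(X^\varepsilon(Yd^2)^{1/4})$. These $\ell$ contribute $O(X^{-1/4+\varepsilon}d^{1/2})$.

For $\ell\le X^{1/24}$ we have $Y\ge X^{1/2}$, and so $X^\delta\le Y^{2\delta}$. Central values of elliptic curves are non-negative \cite{Guo}, and $0<L_p(\frac12,E)^{-1}<4$ for every $E$ and $p$. By \eqref{imprimitive} and the case $\ell=1$ of \eqref{unsieved},
$$0\le T(Y;d,\ell)\le\tau(\ell)^2\,T(Y;d,1)\ll\tau(\ell)^2\sqrt{\log X}.$$
Hence the range $X^\delta<\ell\le X^{1/24}$ contributes $O(X^{-8\delta})$.

For $\ell\le X^\delta$ we apply \eqref{unsieved} to each term, and use the triangle inequality for the $\ell^2$-norm in $d$. As $t(d,\ell)\ll1$, the sum of the main terms can be extended to all $\ell$ at a cost of $O(X^{-8\delta})$. By \eqref{Ap},
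$$\sum_{(\ell,6d)=1}\frac{\mu(\ell)}{\ell^{10}}\,t(d,\ell)=\av{\Phi_0}\prod_{p\nmid6d}(G_p-p^{-10})=\A(d)\prod_{p\nmid d}(1-p^{-10}).$$
We have shown that \eqref{sieve} equals
$$\theta(d)\Bigl(\widehat W(0)\A(d)\prod_{p\nmid d}(1-p^{-10})+\mathcal E(d)\Bigr),\qquad\sum_{d\in\D,\ d\le X^\delta}|\mathcal E(d)|^2\ll\log X.$$
Dividing by \eqref{count} proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
Let $\varepsilon'>0$ be small. Choose non-negative $W^-,W^+\in C_c^\infty(\RR^2)$ which lie below and above the indicator function of the box $\max(4|x|^3,27y^2)\le1$, and whose integrals differ by at most $\varepsilon'$. The count \eqref{count} also holds for this indicator function. Since the central values are non-negative, for large $X$ and all $d\le X^\delta$ in $\D$ we have
$$|M(\F_d;X)-\A(d)|\ll\varepsilon'+\sum_\pm|M(\F_d;W^\pm,X)-\A(d)|,$$
with an absolute implied constant. We apply Theorem \ref{main} to $W^+$ and $W^-$. The first claim follows from Chebyshev's inequality, and the second from the Cauchy--Schwarz inequality.
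\end{proof}

\begin{proof}[Proof of Corollary \ref{sha}]
By the Birch and Swinnerton-Dyer formula, $S(E)$ is $L(\frac12,E)$ divided by the real period of $E$. For $E=E_{a,b}^{(d)}\in\F_d(X)$, this period is
$$u(a,b)\,(d^6X)^{-1/12}\,\varpi(aX^{-1/3},bX^{-1/2}),$$
where
$$\varpi(x,y)=\int_{z^3+xz+y>0}\frac{dz}{\sqrt{z^3+xz+y}},$$
and $u(a,b)\in\{1,2,3,6\}$ is the scaling factor which leads to a minimal model. By the proof of Lemma \ref{twothree}, $u$ has period $6^7$.

The estimate of \eqref{sieve} used only that $\Phi_0$ is non-negative, has period $6^7$, and is invariant under $(a,b)\mapsto(\ell^4a,\ell^6b)$ for $(\ell,6)=1$. It therefore applies to $\Phi_0/u$, and the main term is multiplied by $\av{\Phi_0/u}/\av{\Phi_0}$. On the box $\max(4|x|^3,27y^2)\le1$, the function $1/\varpi$ is bounded, and it is continuous and positive away from the curve $4x^3+27y^2=0$. We approximate its restriction to the box from above and below by smooth functions, and argue as for Corollary \ref{sharp}. The constant $C_0$ is $\av{\Phi_0/u}/\av{\Phi_0}$ times the mean of $1/\varpi$ on the box.
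\end{proof}

\section{The exceptional twists}\label{exceptional}

We end with some comments on the bound $\log X$ in \eqref{intro}. They are not used in the proofs.

By Lemma \ref{principal}, the principal sum gives the predicted main term for every $d$ in our range, including $d=1$, with a power saving. Any failure of Conjecture \ref{conj} must then come from the dual sum. Up to the adjustments for square factors and for the conductor, its average is the inner product of the root number $\omega_E$ with the function
$$(a,b)\longmapsto\chi_d(\Delta)\sum_{n\le X^{1/3}}\frac{\lab(n)\chi_d(n)}{\sqrt n}.$$
For fixed $d$, the mean square of this function is governed by the diagonal $\sum_n1/n$, which is the source of the logarithm. Theorem \ref{main} is Bessel's inequality for these functions.

The only property of $\omega_E$ that we used is that it is bounded. A bounded function may well correlate with any one member of an orthogonal system, so the argument cannot exclude a given $d$ from the exceptional set. For $d=1$, the term $n=1$ alone is the average root number of all elliptic curves. A proof of Conjecture \ref{conj} for $d=1$ thus seems to require new information on the M\"obius function along the values of $4a^3+27b^2$.

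\end{document}
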